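\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\g}{\mathfrak g}\newcommand{\s}{\mathfrak s}\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}\newcommand{\fc}{\mathfrak c}
\newcommand{\gl}{\mathfrak{gl}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\csp}{\mathfrak{csp}}\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\spe}{\mathfrak{spe}}\newcommand{\psq}{\mathfrak{psq}}
\newcommand{\bG}{\mathbf G}\newcommand{\tS}{\tilde S}\newcommand{\ot}{\otimes}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Der}{Der}
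\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{Simple Lie superalgebras in characteristic greater than five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite dimensional simple Lie superalgebra with nonzero odd part over an algebraically closed field of characteristic $p>5$ is shown to be either classical, or a filtered deformation of a partial Cartan--Tanaka prolongation of a pair $(\g_-,\g_0)$ from an explicit list. All the pairs in the list exist over the complex numbers. This proves the super Kostrikin--Shafarevich conjecture at the level of nonpositive parts, with no hypothesis on the even part, on restrictedness or on gradings.
\end{abstract}

\maketitle

\section{Introduction}

The simple complex Lie superalgebras of finite dimension \cite{Kac77} and those of polynomial vector fields \cite{Kac98,LS} are known. Both kinds have finite dimensional analogues in characteristic $p$.

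Small characteristics offer more. Elduque \cite{Eld} determined when an orthogonal Lie algebra and its spin module form a Lie superalgebra, and found two new simple ones, with even parts $\so_{13}$ for $p=3$ and $\so_{11}$ for $p=5$. Other examples followed \cite{CE}. Bouarroudj, Grozman and Leites \cite{BGL} then classified the modular Lie superalgebras with a Cartan matrix, and among these there is no exception for $p>5$.

For Lie algebras, the theorem of Block, Wilson, Strade and Premet \cite{Str} says that for $p>5$ every simple algebra is a filtered deformation of an analogue of a complex one. The super Kostrikin--Shafarevich conjecture \cite[Conjecture 1]{Lei} predicts the same for superalgebras. According to the account in \cite{BGLL}, only those with a Cartan matrix have been classified. (See \cite{BZ,Zub} for recent work on algebraic supergroups.)

The purpose of this paper is to treat an arbitrary simple Lie superalgebra for $p>5$. It will be proved (Theorem \ref{th:main}) that it is classical, or else has a filtration whose associated graded superalgebra has the nonpositive part of a complex one. The ten series of vector fields and the five exceptions $E(1,6)$, $E(3,6)$, $E(3,8)$, $E(4,4)$, $E(5,10)$ all come out of the proof, and nothing peculiar to characteristic $p$ does. This is not a classification up to isomorphism: neither the possible positive parts, which include the choice of heights of the divided powers, nor the filtered deformations are enumerated here.

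The main idea is to regard the odd elements as sections of a bundle over a homogeneous space of the even part, and to evaluate the Jacobi identity at one point. This bounds the order of the bracket as a differential operator, and what is left is linear algebra. The classification of simple Lie algebras is used, but no classification of superalgebras. The weight arguments of Section 4 are modelled on \cite{Eld} and \cite{Kac77}. The use of operators of rank one goes back to \cite{GQS} (see also \cite{LS}), and the computation with tensor modules in Section 6 is of the kind found in \cite{Rud,Shen}.

\smallskip
\emph{The ground field $k$ is algebraically closed of characteristic $p>5$, and the algebras under study are finite dimensional.}
\smallskip

Section 2 contains the statement. An irreducible quotient of the odd part is analysed in Section 3: it is imprimitive, or primitive with a factor of Cartan type, or primitive and classical. The last case is settled in Section 4. In the other two, Sections 5 and 6 provide a suitable base point, called a frame, and the frames are classified in Sections 7 and 8.

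\section{Filtrations}

Let $L=E\oplus F$ be a simple Lie superalgebra with even part $E$ and odd part $F\ne0$. Then $E=[F,F]$. Write $xv=[x,v]$ for $x\in E$, $v\in F$, so that
\begin{equation}\label{eq:J}
[u,v]w+[v,w]u+[w,u]v=0\qquad(u,v,w\in F).
\end{equation}

Let $L_{(0)}$ be a proper subalgebra and $L_{(-1)}\supseteq L_{(0)}$ an $L_{(0)}$-submodule which generates $L$. They define a filtration by
\[
L_{(-i-1)}=L_{(-i)}+[L_{(-1)},L_{(-i)}],\quad
L_{(i)}=\{x\in L_{(i-1)}:[x,L_{(-1)}]\subseteq L_{(i-1)}\}\quad(i\ge1).
\]
The graded superalgebra $\g=\gr L$ is transitive. Hence it is a graded subalgebra, with the same nonpositive part, of the Cartan--Tanaka prolongation of $(\g_-,\g_0)$; this is what is meant by a partial prolongation. The pair $(\g_-,\g_0)$ will be called a \emph{symbol} of $L$. When $L_{(-1)}$ is not mentioned, it is $L$.

\begin{theorem}\label{th:main}
Let $L$ be a simple Lie superalgebra over $k$ with nonzero odd part. Then either:
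\begin{itemize}
\item $L$ is isomorphic to $\osp(m|2n)$, $\psq(n)$, $D(2,1;\alpha)$, $G(3)$ or $F(4)$, or
\item $L$ has a symbol in the following table.
\end{itemize}
\end{theorem}

\begin{center}\small
\begin{tabular}{rlll}
&$\g_{-1};\ \g_{-2};\ \g_{-3}$&an ideal of $\g_0$&complex models\\ \hline
1&$(m|n)$&$\fsl(m|n)$&$W$, $S$\\
2&$(2r|n)$&$\osp(n|2r)$&$H$\\
3&$(2r|n);\ (1|0)$&$\osp(n|2r)$&$K$, $E(1,6)$\\
4&$(m|m)$, $m\ge3$&$\spe(m)$&$HO$, $SHO$\\
5&$(m|m);\ (0|1)$, $m\ge2$&$\spe(m)$&$KO$, $SKO$, $\widehat{HO}$, $\widehat{SHO}$\\
6&$(2|2)$&$\mathfrak{cl}_4$&$\Der SKO(2,3;1)$\\
7&$(4|4)$&$\hat{\mathfrak p}(4)$&$E(4,4)$\\
8&$(k^3)^*\ot k^2;\ k^3$&$\fsl_3\oplus\fsl_2$&$E(3,6)$\\
9&$(k^3)^*\ot k^2;\ k^3;\ k^2$&$\fsl_3\oplus\fsl_2$&$E(3,8)$\\
10&$\Lambda^2(k^5)^*;\ k^5$&$\fsl_5$&$E(5,10)$\\
11&$k^a\ot k^b$&$\fsl_a+\fsl_b$&$\fsl(a|b)$\\
12&$k^{2n}$&$\fsp_{2n}$&$\osp(2|2n)$\\
13&$S^2k^n$ or $\Lambda^2k^n$&$\fsl_n$&$\spe(n)$
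\end{tabular}
\end{center}

Here $(m|n)$ is a superspace of even dimension $m$ and odd dimension $n$, and $\g_{-1}$ is odd in rows 8--13. In row 1, $\g_0=\gl(1|1)$ if $m=n=1$. In rows 3 and 5, $\g_-$ is a Heisenberg superalgebra, and the hats in row 5 denote central extensions. The superalgebra $\mathfrak{cl}_4$ consists of the elements of degree $\le2$ in the Clifford algebra on four generators, acting on spinors. Finally, $\hat{\mathfrak p}(4)$ is the central extension of $\spe(4)$ in its spinor module \cite{Kac98}.

The proof takes the rest of the paper. Fix a maximal submodule $F'$ of $F$, put $V=F/F'$, and let $G\subseteq\gl(V)$ be the image of $E$ and $N$ the kernel. The \emph{skew prolongation} of a linear Lie algebra $G$ is
\[
G^{[1]}=\{M\in\Hom(V,G): M(v)v=0\text{ for all }v\}.
\]

\begin{lemma}\label{le:first}
If $F'=0$ then $E=G$, and if $F'\ne0$ then $G^{[1]}\neq0$. The module $F$ has no one dimensional quotient. Moreover, one of the following holds:
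\begin{itemize}
\item[(S)] the values of the elements of $G^{[1]}$ span $G$;
\item[(N)] every $c\in[G,G]$ with $\ad c$ nilpotent is nilpotent.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:J}, each $g\in F'$ induces an element $M_g=[g,\cdot\,]$ of $G^{[1]}$. If all $M_g$ vanish, then $N+F'$ is a proper ideal, so it is zero. If $\dim V=1$, then $G^{[1]}=0$, so $F=kv$ and $E=k[v,v]$ is central, which is absurd. This applies to any choice of $F'$.

If (S) fails, the spaces $M_g(V)$ span a proper ideal $G'$, and the bracket induces a surjection $V\ot V\to G/G'$. If $\ad c$ is nilpotent, some $c^{p^s}$ is a scalar $\lambda$. It acts as $2\lambda$ on $V\ot V$ and as $0$ on $G/G'$, so $\lambda=0$.
\end{proof}

\section{Irreducible linear Lie algebras}

In this section $G\subseteq\gl(V)$ is any irreducible Lie algebra. Block's theorem \cite{Blo} states that a finite dimensional differentiably simple algebra is $S\ot O$, with $S$ simple and $O=k[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p)$, $r\ge0$. The maximal ideal of $O$ will be denoted by $\m$.

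Let $A\ne0$ be an associative subalgebra of $\End V$ normalized by $G$. A minimal $G$-invariant ideal $I$ of $A$ satisfies $IV=V$. So it is differentiably simple, and has a unit, which must be $1$. Therefore
\begin{equation}\label{eq:block}
A\cong\Mat_d(k)\ot O,\quad\text{and $A$ has no proper nonzero invariant ideal.}
\end{equation}
Call $G$ \emph{primitive} if always $O=k$.

A module will be called \emph{isotypic} if it is a direct sum of isomorphic irreducible modules. If $V$ is isotypic for $H\subseteq\gl(V)$, then no nonzero ideal of $H$ acts nilpotently, and all the composition factors for an ideal are isomorphic. Hence \emph{every spanning set of a nonzero abelian ideal of $H$ contains an invertible operator}.

\begin{lemma}\label{le:AD}
Let $A,D$ be operators such that $u=[D,A]$ is invertible and commutes with $A$. If $w\ne0$ and $A^jw=0$, then $w,Dw,\dots,D^{p-j}w$ are linearly independent.
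\end{lemma}
\begin{proof}
If $A^iw=0\ne A^{i-1}w$ and $i<p$, then $A^iDw=-iuA^{i-1}w\ne0$ and $A^{i+1}Dw=0$.
\end{proof}

For a bilinear map $M$ and an operator $z$, write $z_1M=M(z\cdot,\cdot)$, $z_2M=M(\cdot,z\cdot)$ and $z_3M=z\circ M$. The lemma will be applied to
\begin{equation}\label{eq:AD}
A=z_3-z_1,\qquad D=\delta_3-\delta_2,\qquad [D,A]=[\delta,z]_3.
\end{equation}

\begin{lemma}\label{le:S}
Assume \textup{(S)}.
\begin{enumerate}
\item[\textup{(i)}] There are no $z,\delta\in G+k$ such that $[\delta,z]$ is invertible and commutes with $z$, $(\ad z)^4G=0$, and a cubic polynomial in $\ad\delta$ annihilates $[z,G]$.
\item[\textup{(ii)}] Let $k\subseteq\n\subseteq H\subseteq P$ be subalgebras of $G+k$, with $V$ isotypic for $H$, $\n$ an ideal of $P$, and $[G,\n]\subseteq P$. If $\n$ contains no ideal of $G+k$ larger than $k$, then $\n$ is abelian.
\end{enumerate}
\end{lemma}
\begin{proof}
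(i) Take $M\in G^{[1]}$, regarded as a skew-symmetric map, with $M'=(z_3-z_2)M\ne0$. Since $(z_3-z_2)^4M=0$, skew-symmetry gives $A^4M=0$, so $A^4M'=0$. But a cubic polynomial in $D$ kills $M'$, contrary to Lemma \ref{le:AD}.

(ii) Put $G_0=P$, $G_1=\n$ and $G_{i+1}=\{x\in G_i:[x,G]\subseteq G_i\}$ for $i\ge1$. These ideals of $P$ decrease to $k$, and $[\n,G_i]\subseteq G_{i+1}$. Suppose that $j\ge1$ is maximal with $[\n,G_j]\ne0$. This is an abelian ideal of $H$, central in $\n$, so some $[\delta,z]$ with $\delta\in\n$, $z\in G_j$ is invertible. Also $(\ad z)^4G=0$ and $(\ad\delta)^3G_{j-1}=0$, contrary to (i).
\end{proof}

By \cite{Str}, a simple Lie algebra is classical or of Cartan type. The derivations of a classical one are inner, except that $\Der\mathfrak{psl}_n=\mathfrak{pgl}_n$ for $p\mid n$. Its universal central extension is the Lie algebra of the simply connected group \cite{vdK}, whose restricted irreducible modules are the modules $L(\lambda)$ of the group with $\lambda$ restricted \cite{Jan}.

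\begin{proposition}\label{pr:prim}
Let $G$ be primitive and satisfy \textup{(S)} or \textup{(N)}. Then $(G+k)/k$ is semisimple and its minimal ideals, to be called the \emph{factors} of $G$, are simple. If they are all classical, with simply connected group $\bG$, then $V=L(\lambda)$ with $\lambda$ restricted, and $\bG$ normalizes $G$.
\end{proposition}
\begin{proof}
Let $I/k$ be a minimal ideal. By primitivity $V$ is isotypic for $I$, and the center of $I$ is $k$. If $I/k$ is abelian, then $[\delta,z]=1$ for some $\delta,z\in I$, contrary to (N) or to Lemma \ref{le:S}(i). So $I/k=S\ot O$. If $O\ne k$, the preimage $\n$ of $S\ot\m$ is a nonabelian nilpotent ideal of $I$. Under (N) the ideal $\n\cap[I,I]$ would act nilpotently. Under (S), Lemma \ref{le:S}(ii) applies with $H=I$ and $P$ the normalizer of $\n$. Thus $O=k$.

Let the factors be classical, and let now $I$ be the preimage of their sum. Each $I+kx$ is an ideal, so it generates a simple algebra. Hence $x$ lies in the algebra generated by $I$, and $I$ is irreducible. If the $p$-character of $V$ is not zero, then some long root vector $z$ is invertible, as these vectors span. This contradicts (N), or Lemma \ref{le:S}(i) with $\delta$ the coroot. Finally, $G$ lies between the image of $\operatorname{Lie}\bG$ and its extension by scalars and diagonal derivations.
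\end{proof}

\section{Classical type}

Let $G$, $V=L(\lambda)$ and $\bG$ be as at the end of Proposition \ref{pr:prim}. Denote by $\Phi$ the root system, $\Phi_0=\Phi\cup\{0\}$, and by $e_\beta,f_\beta$ the root vectors of weights $\pm\beta$. Let $v$ and $v_-$ be highest and lowest weight vectors, $\lambda^*=-w_0\lambda$, and $\theta$ the highest root of a factor. The roots $\beta>0$ with $f_\beta v\ne0$, called \emph{active}, are those not orthogonal to $\lambda$.

Over $\mathbb C$ the next result is contained in \cite{Kac77} (see \cite{Gal}).

\begin{proposition}\label{pr:skew}
If $G^{[1]}\ne0$, then $\operatorname{Lie}\bG$ acts either:
\begin{itemize}
\item as $\fsl(V)$, $\so(V)$ or $\fsp(V)$, or
\item as $\fsl_a+\fsl_b$ on $k^a\ot k^b$, or as $\fsl_n$ on $S^2k^n$ or $\Lambda^2k^n$, or
\item as a simple algebra of rank $\ge2$ on itself, and then $G^{[1]}=k\ad$.
\end{itemize}
\end{proposition}
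\begin{proof}
Suppose that $V=V_1\ot V_2$, where one factor acts on $V_1$ and the others on $V_2\neq k$. Write $0\ne M=A\ot1+1\ot C$. For $u=a\ot b$ and $u'=a'\ot b'$,
\[
A(u)a'\ot b'+a'\ot C(u)b'+A(u')a\ot b+a\ot C(u')b=0.
\]
If $A$ took only scalar values we could assume $A=0$, and independent $a,a'$ would give $C=0$. If $\dim V_1\ge3$, independent $b,b'$ show that $A(a\ot b)$ preserves every plane through $a$. So, up to a scalar, it is $a'\mapsto\varphi(a')a$, and by linearity $\varphi$ does not depend on $a$. Hence the first factor acts as $\fsl(V_1)$, as it also does if $\dim V_1=2$. The same holds for $V_2$.

Let there be one factor. The space $\{M(v):M\in G^{[1]}\}$ is nonzero, annihilates $v$ and is stable under the Borel subgroup. So $M(v)=e_\theta$ for some weight vector $M$. Then $0\ne e_\theta v_-=-M(v_-)v$, whence $\lambda+\lambda^*=\theta+\beta$ with $\beta$ zero or a positive root. Pairing with $\theta^\vee$ shows that $\beta=\theta$ or $\beta\perp\theta$. If $\beta=\theta$, then $V$ is the adjoint module or a symmetric square for $\fsl_n$. Otherwise $\langle\lambda,\theta^\vee\rangle=1$, and the solutions which are not in the statement are
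\[
(B_3,\omega_3),\ (B_4,\omega_4),\ (C_n,\omega_2)_{n\ge3},\ (F_4,\omega_4),\ (G_2,\omega_1),\ (D_5,\omega_5),\ (E_6,\omega_1)
\]
and their duals.

In these cases $w=f_\theta v$ is extremal and $M(w)v=-v$. Conjugating by the reflection in $\theta$, we get $M'$ of weight $-\lambda$ such that $h=M'(v)\ne0$ has weight $0$. From $hu=-M'(u)v$ it follows that $h$ kills $v$ and all weight spaces $V_{\lambda-\eta}$ with $\eta\notin\Phi$. For $D_5$ and $E_6$ these form the third level of the grading defined by $\lambda$, and this forces $h=0$. In the other cases $hv_-=0$, so $\lambda(h)=0$, and $\beta(h)=0$ for every active $\beta$ with $2\lambda-\beta\notin\Phi$. Such roots span, except for $B_3$ and $G_2$. There $M'(f_\beta v)=\beta(h)f_\beta$, so
$\beta(h)f_\beta f_\gamma v+\gamma(h)f_\gamma f_\beta v=0$.
For distinct $\beta,\gamma$ in $\{\epsilon_1,\epsilon_2,\epsilon_3\}$, respectively in $\{\alpha_1,\alpha_1+\alpha_2\}$, one has $f_\beta f_\gamma v=-f_\gamma f_\beta v\ne0$. Thus $\beta(h)=\gamma(h)$, and again $h=0$.

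Finally let $V$ be adjoint, graded by $\theta^\vee$, and let $M$ be arbitrary. Then $x=M(e_\theta)$ kills $e_\theta$ and maps $V$ into $Ge_\theta=k\theta^\vee+V_1+V_2$. In rank $\ge2$, a homogeneous $x$ with these properties lies in $ke_\theta$. So $M(e)\in ke$ for all long root vectors $e$. They form an irreducible cone which spans, and hence $M\in k\ad$.
\end{proof}

\begin{lemma}\label{le:equiv}
Let $Y$ be a $\bG$-module generated under $\operatorname{Lie}\bG$ by a highest weight vector $v$ of weight $\lambda$, and let $X$ be a $\bG$-module whose weights take values in $[-3,3]$ on the coroots. Then every $\operatorname{Lie}\bG$-map $Y\ot Y\to X$ is a $\bG$-map. It is determined by the image of $v\ot v_-$, whose weight $\lambda+w_0\lambda$ is fixed by $w_0$.
\end{lemma}
\begin{proof}
The vector $v\ot v_-$ generates $Y\ot Y$. The maps form a $\bG$-module whose weights are of the form $p\mu$, with $p\mu+\lambda+w_0\lambda$ a weight of $X$. Comparing $\mu$ with its reflection in $\beta$ gives $2p|\langle\mu,\beta^\vee\rangle|\le6$. So $\mu=0$.
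\end{proof}

\begin{theorem}\label{th:classical}
Theorem \ref{th:main} holds if $G$ is primitive and all its factors are classical.
\end{theorem}
\begin{proof}
If $F'\ne0$, the subalgebra $E+F'$ gives the symbol $(V,G)$. By Proposition \ref{pr:skew} it is in row 1, 2, 11, 12 or 13, unless $V=S$ is adjoint.

In that case let $F''=\{g\in F':M_g=0\}$. For $x\in N$ write $M_{xu}=\varphi(u)\ad$. Then $\varphi(u)\ad u=0$, so $NF\subseteq F''$ and the ideal $N+F''$ is zero. Thus $E=G$ and $\dim F'=1$. Since $F$ has no one dimensional quotient, it does not split over $S$, and $E$ contains no scalars. As $H^1(S,S^*)\cong\Der S/S$, we get $S=\mathfrak{psl}_n$, $p\mid n$ and $F\cong\fsl_n$. If $F'=0$, then $E=[F,F]$ contains no scalars either.

So we may assume that $E$ lies between the sum of its $r$ factors and their derivation algebra, and that $F$ is $L(\lambda)$ or $\fsl_n$. By Lemma \ref{le:equiv}, $\lambda=\lambda^*$ and the bracket is determined by the element $h=[v,v_-]$, of weight $0$, which acts nontrivially on every factor. Rescaling $h$ does not change $L$.

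If $2\lambda$ is a root, then $F$ is the natural module of $\fsp_{2n}$ and $L=\osp(1|2n)$. Otherwise $[v,v]=0=[v_-,v_-]$, so $hv=hv_-=0$. Write $c_\eta=\eta(h)$ for $\eta$ in the root lattice, and $c_i=c_{\alpha_i}$. Then $c_{2\lambda}=0$, and $c_i=0$ if $\alpha_i$ is not active. Identity \eqref{eq:J}, for $(v,v_-,w)$ and for $(f_\beta v,f_\gamma v,v_-)$, gives:
\begin{gather}
\text{if $\lambda-\eta$ is a weight and $c_\eta\ne0$, then $\eta\in\Phi$ or $2\lambda-\eta\in\Phi_0$;}\label{eq:W}\\
c_\beta f_\beta f_\gamma v+c_\gamma f_\gamma f_\beta v=0\quad\text{unless }2\lambda-\beta-\gamma\in\Phi_0.\label{eq:R}
\end{gather}

Let $\mu=\sum\mu_j\omega_j$ be the component of $\lambda$ in one factor. We claim that $\mu$ is fundamental, or the factor is $\fsl_2$ and $\mu_1\le3$, or $r=1$ and $\lambda=\theta$ in type $A$. Take $i$ with $c_i\ne0$. If $\mu_i\ge2$, then $2\mu-2\alpha_i\in\Phi_0$ by \eqref{eq:W}, which is possible only for $\fsl_2$, with $\mu_1\le3$. Let $\mu_i=1$, and let $j$ be a nearest other node with $\mu_j\neq0$. Reflect $\alpha_j$ along the path towards $i$, to get a root $\gamma$ with $c_\gamma=c_j$ and $\langle\mu,\gamma^\vee\rangle=\mu_j$, such that $x=-\langle\gamma,\alpha_i^\vee\rangle$ and $y=-\langle\alpha_i,\gamma^\vee\rangle$ are positive. If $2\lambda-\alpha_i-\gamma\in\Phi_0$, pairing with $\theta^\vee$ gives $r=1$ and $\lambda=\theta$, so the type is $A$. Otherwise apply $e_{\alpha_i}$ and $e_\gamma$ to \eqref{eq:R}:
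\[
(1+x)c_i+c_j=0,\qquad \mu_jc_i+(\mu_j+y)c_j=0.
\]
Then $c_j\ne0$, so $\mu_j=1$ and
\begin{equation}\label{eq:xy}
(1+x)(1+y)\equiv1\pmod p.
\end{equation}
This leaves only $G_2$ with $p=7$, $\mu=\omega_1+\omega_2$ and $c_2=-4c_1$, where $\eta=\alpha_1+\theta$ violates \eqref{eq:W}. The claim is proved.

For a self-dual $\omega_i$, let $d$ and $m_i$ be the coefficients of $\alpha_i$ in $2\omega_i$ and in $\theta$. The coefficient of $\alpha_i$ in $\eta$, for the weights $\omega_i-\eta$, takes all values from $0$ to $d$. The inverse Cartan matrices show that
\begin{equation}\label{eq:d}
d\le2m_i+2\quad\text{implies}\quad d\le6.
\end{equation}

Let $r=1$. The relation $c_{2\lambda}=0$ excludes $\fsl_2$. For $\lambda=\theta$ in type $A$ it determines $h$ up to a scalar, so the bracket lifted to $\fsl_n$ is that of $\psq(n)$, and $L=\psq(n)$. For $\lambda=\omega_i$ it says that $p\mid d$. But by \eqref{eq:W}, $p$ divides every integer strictly between $m_i$ and $d-m_i$. So $d\le2m_i+2$, and \eqref{eq:d} gives a contradiction.

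Let $r\ge3$, and let $\beta,\gamma$ be active roots of different factors. By \eqref{eq:W}, $c_\beta=-c_\gamma$, unless $r=3$, all three modules are natural symplectic ones, and $\beta,\gamma$ are long. If $c_\beta=-c_\gamma$ always, then $h=0$. So we have three natural symplectic modules. If all have dimension $2$, then $c_{2\lambda}=0$ defines $D(2,1;\alpha)$. If one is larger, take $\beta$ short in it. Since $c_{\rm long}=2c_{\rm short}$, the other two have dimension $2$, $h$ is determined, and $L=\osp(4|2n)$.

Let $r=2$ and $\lambda=\mu+\mu'$. Suppose that neither $2\mu$ nor $2\mu'$ is a root. By \eqref{eq:W}, $c_\beta$ has a constant value $c\ne0$ on the active roots of the first factor. There is a weight $\mu-\eta$ where $\eta$ has degree two in the active simple roots, and $c_\eta=2c$ violates \eqref{eq:W}.

So we may assume that the second module is the natural module of $\fsp_{2n}$. Since $w_0h=\pm h$ according as $F$ is orthogonal or symplectic, $L(\mu)$ is orthogonal. Now \eqref{eq:W} says that $\eta\in\Phi$ for every weight $\mu-\eta\ne-\mu$ with $c_\eta\ne0$. For $\mu=\omega_i$ this gives $d\le m_i+2$, then $d\le6$, and then $2\mu-\alpha_i\in\Phi$. Hence $4|\mu|^2\le|\theta|^2+|\alpha_i|^2$. Thus $L(\mu)$ is the natural module of $\so_m$ ($d=2$; this includes the case of $\fsl_2$), the spin module of $\so_7$ ($d=3$), or the seven dimensional module of $G_2$ ($d=4$). The relation $dc_i+c_{2\mu'}=0$ determines $h$. If $n\ge2$, then \eqref{eq:W} for $\alpha_i$ plus a short active root of $\fsp_{2n}$ gives $2c_i+c_{2\mu'}=0$, so $d=2$. Therefore $L$ is $\osp(m|2n)$, $F(4)$ or $G(3)$.
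\end{proof}

\begin{remark}
Both exceptional superalgebras with a Cartan matrix in characteristic $5$ are visible in this proof. The spin module of $\so_{11}$ in \cite{Eld} has $d=5$, and $\mathfrak{brj}(2;5)$ in \cite{BGL} is the solution $\{x,y\}=\{1,2\}$ of \eqref{eq:xy}.
\end{remark}

\section{Frames}

A \emph{frame} is a subspace $F_1\subset F$ whose stabilizer $P$ in $E$ is proper and acts irreducibly on $U=F/F_1$. Put $T=E/P$, $m=\dim T$, $n=\dim U$, and let
\[
B:F\times F\to T
\]
be the bracket modulo $P$. Its values span $T$. The actions of $x\in P$ are written $x_T$, $x_U$, and the images of $P$ are $P_T$, $P_U$. Elements of $E$ and $F$ will not be distinguished from their classes, and $\xi\ot w$ denotes the map $t\mapsto\xi(t)w$.

Put $F_0=F$ and $F_{j+1}=\{v\in F_j:Ev\subseteq F_j\}$ for $j\ge1$. The \emph{jet} of $v\in F_j$ is the symmetric map $T^j\to U$, $(t_1,\dots,t_j)\mapsto t_1\cdots t_jv$. For $j=1$ it is denoted by $\sigma_v$. The $\sigma_v$ form a submodule $\Sigma\subseteq\Hom(T,U)$ with no common kernel. The Jacobi identity gives, for $v,w\in F_1$ and $u,u'\in F$:
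\begin{align}
&\sigma_v(B(v,v))=0,\quad\text{and hence}\quad B(F_2,F_2)=0;\label{eq:1}\\
&[u,u']_T(t)=-B(tu,u')-B(u,tu')&&\text{if }B(u,u')=0;\label{eq:2}\\
&[v,w]_U(u)=-\sigma_vB(w,u)-\sigma_wB(v,u)&&\text{if }B(v,w)=0;\label{eq:3}\\
&2[v,u]_U(u)=-\sigma_vB(u,u)&&\text{if }B(v,u)=0.\label{eq:4}
\end{align}
The frame is \emph{full} if, for $j\le4$, every symmetric map $T^j\to U$ is a jet.

\begin{lemma}\label{le:imprim}
If $G$ is not primitive, there is a full frame.
\end{lemma}
\begin{proof}
Let $O\ne k$ be as in \eqref{eq:block}, let $P$ be the stabilizer of $\m$, and let $F_1$ be a maximal $P$-submodule containing the preimage of $\m V$. Then $T$ embeds in $(\m/\m^2)^*$. For $f\in\m$ with differential $\xi\in T^*$, the jet of $f^ju$ is $j!\,\xi^j\ot u$. In particular, $P$ is the whole stabilizer of $F_1$.
\end{proof}

\begin{lemma}\label{le:full}
In a full frame, $P$ is a maximal subalgebra of $E$, $P_U$ is primitive, and there is a nonzero polynomial map $t:T^*\to T$ with $\xi\ot t(\xi)\in P_T$ for all $\xi$.
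\end{lemma}
\begin{proof}
Suppose that there is no such map. Let $w_j\in F_j$ have jet $\xi^j\ot w$. For $v\in F_3$, \eqref{eq:1} and \eqref{eq:2} give $[v,w_2]_T=-\xi\ot B(v,w_1)$, so $B(F_3,F_1)=0$. Next, for $v\in F_4$ we have $[v,w_1]_T=-\xi\ot B(v,w_0)$, so $B(F_4,F)=0$. If $B(F_{j+1},F)=0$ and $j\le3$, then $[w_{j+1},u]_T=-\xi\ot B(w_j,u)$, so $B(F_j,F)=0$. Thus $B=0$, which is absurd.

Let $P'\supsetneq P$ be a subalgebra and $B'$ the bracket modulo $P'$. If $B'(u,u')=0$ and $t\in P'$, then $B'(tu,u')+B'(u,tu')=0$. The same steps, with $\xi(t)\ne0$, give $B'=0$. So $P'=E$.

If $P_U$ were not primitive, the construction of Lemma \ref{le:imprim} would give a subalgebra $P''\subsetneq P$ and a subspace of $U$ with all jets of order $\le4$ along $P/P''$. By the Poincar\'e--Birkhoff--Witt theorem, its preimage in $F$ would be a full frame, with the nonmaximal stabilizer $P''$.
\end{proof}

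For a submodule $T_0\subseteq T$, the bracket induces $\Omega:\Lambda^2T_0\to T/T_0$. If $P$ is maximal and $0\ne T_0\ne T$, then $\Omega\ne0$.

\begin{lemma}\label{le:T}
In a full frame with $m\ge2$, $T$ has a unique minimal submodule $T_0$, and $\dim T_0\ge2$. The algebra $P|_{T_0}$ has an ideal $\s$ equal to $\fsl(T_0)$ or $\fsp(T_0)$, and $P_T$ contains
\[
\fr=\{x\in\Hom(T,T_0):x|_{T_0}\in\s\}.
\]
If $T\ne T_0$, then $\s=\fsp(T_0)$.
\end{lemma}
\begin{proof}
Let $T_0$ be spanned by the values of all the maps $t$ in Lemma \ref{le:full}. For $x\in P_T$, the map $\xi\mapsto xt(\xi)+dt_\xi(\xi x)$ is again of this kind, so $T_0$ is a submodule. A nonzero subspace stable under all $\xi\ot t(\xi)$ contains $t(\xi)$ for generic $\xi$, and hence contains $T_0$. If $T_0\neq T$, then $\Omega\ne0$, so in any case $\dim T_0\ge2$.

An irreducible linear Lie algebra containing an idempotent of rank one is the general linear algebra, as the eigenspace decomposition shows. So we may assume that $\xi(t(\xi))=0$ always. The transvection groups $1+k\,\xi\ot t(\xi)$ normalize $P|_{T_0}$ and generate an irreducible group. By \cite{McL}, an irreducible group generated by full groups of transvections is $SL$ or $Sp$. So $P|_{T_0}$ contains $\fsl(T_0)$, or lies between $\fsp(T_0)$ and $\csp(T_0)$.

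The ideal $I=P_T\cap\Hom(T,T_0)$ restricts to an algebra containing $\s$, so the kernel of the restriction is $\Hom(T/T',T_0)$ for some $T'\supseteq T_0$. Since $H^1(I|_{T_0},T_0)=0$, the space $T'$ is the sum of $T_0$ and of vectors killed by $I$. But no nonzero vector is killed by all $\xi\ot t(\xi)$. So $T'=T_0$ and $\fr\subseteq I$. The last assertion holds because $\Omega$ is $\s$-invariant.
\end{proof}

Suppose that the frame is full and $T$ is irreducible, and put $\s=0$ if $m=1$. Let $\h$ be the kernel of $P\to P_T$. By primitivity, $U=U_1\ot U_2$, where $\h$ generates $1\ot\End U_2$, and $P_T$ acts projectively on $U_1$. Since $\dim P_T/\s\le1$, primitivity also shows that this action comes from an irreducible representation $\rho$ of $\s$. Thus, extending $\rho$ to $P_T$,
\begin{equation}\label{eq:U12}
x_U\in\rho(x_T)\ot1+1\ot\End U_2\qquad(x\in P).
\end{equation}
Up to scalars, $U_2$ has at most one $\h$-invariant bilinear form. Such a form is nondegenerate, and symmetric or skew-symmetric.

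\section{Cartan type}

A frame will be called \emph{fundamental} if the following conditions hold.
\begin{itemize}
\item $T$ has a submodule $T_0$, $\dim T_0\ge2$, such that $P|_{T_0}$ has an ideal $\s=\fsl(T_0)$ or $\fsp(T_0)$. Either $T=T_0$, or $\dim T/T_0=1$, $\Omega$ is nondegenerate and $\Sigma\supseteq\Hom(T/T_0,U)$.
\item $U$ is the module of a fundamental representation $\rho$ of $\s$, and $x_U-\rho(x|_{T_0})$ is a scalar for $x\in P$.
\item For $\xi\in T_0^*$, let $W_\xi$ be the sum of the spaces $\rho(e)U$ over the transvections $e=\xi\ot t\in\s$. For $w\in W_\xi$ and $j=1,2$, the map $\xi^j\ot w$ is the restriction to $T_0$ of a jet.
\end{itemize}
For a fundamental frame put $U_1=U$ and $U_2=k$. For a full frame put $W_\xi=U$.

A simple algebra $S$ of Cartan type has a filtration $S=S_{(-\ell)}\supset\cdots$, with $S_{(0)}$ a maximal subalgebra, such that $X(m;\underline n)^{(\infty)}\subseteq\gr S\subseteq CX(m;\underline n)$ for some $X\in\{W,S,H,K\}$ \cite[Vol.~I, \S4.2]{Str}. Here $\ell=2$ for $K$, and $\ell=1$ otherwise. The algebra $\gr_0S$ acts faithfully on $T_0=\gr_{-1}S$, and has $\s=\fsl(T_0)$ or $\fsp(T_0)$ as an ideal of codimension $\le1$.

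There is a nonabelian subalgebra $\fc$ with
\begin{equation}\label{eq:c}
\fc+[\Der S,\fc]\subseteq S_{(1)}.
\end{equation}
For $W(1;1)$ take $S_{(2)}$. Otherwise take $[S_{(\ell+1)},S_{(\ell+1)}]$. It is nonabelian because $\gr S$ contains $H(2;\underline1)^{(2)}$, $K(3;\underline1)^{(1)}$ or $W(1;2)$, in which respectively $\{x^6,y^6\}$, $[t^2x^5,t^2y^5]$ and $[x^{(p+2)}\partial,x^{(p+3)}\partial]$ are not zero.

\begin{theorem}\label{th:cartan}
If $G$ is primitive and has a factor $S$ of Cartan type, then there is a full or a fundamental frame.
\end{theorem}
\begin{proof}
Let $\tS\subseteq G$ be the perfect ideal over $S$, with the induced filtration. The module $V$ is isotypic for $\tS$. Choose a maximal $\tS_{(0)}$-submodule $V_1$. If it were $\tS$-stable, $V$ would be isotypic for $\tS_{(0)}$. Under (N) this is impossible, as $\tS_{(1)}$ acts nilpotently. Under (S) it contradicts Lemma \ref{le:S}(ii), applied to $H=\tS_{(0)}+k$, its normalizer $P'$, and $\n=\{x\in H:[x,G]\subseteq P'\}$, which is nonabelian by \eqref{eq:c}.

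So the preimage $F_1$ of $V_1$ is a frame. Put $V_j=F_j/F'$. The image $\bar P$ of $P$ in $G$ meets $\tS$ in $\tS_{(0)}$, and hence preserves the filtration of $S$. We have $T_0\subseteq S/S_{(0)}\subseteq T$, and $\tS_{(0)}$ acts trivially on the last quotient.

\smallskip
\emph{First, $\tS_{(1)}$ acts on $U$ by scalars.} This is clear under (N). Assume (S), and suppose that the nilpotent algebra $\n=(\tS_{(1)})_U$ is not scalar. Every $z\in\tS_{(1)}$ has $z_T^3=0$, and $\tS_{(0)}$ is spanned by elements whose minimal polynomial on $T$ has degree $\le4$. There are such a $z$ and such an element $\delta$ for which $[\delta,z]_U$ is invertible and commutes with $z_U$, and $(\ad z_U)^3P_U=0$. Indeed, if $\n$ is abelian use the abelian ideal $[\tS_{(0)},\n]$; if not, take $\delta\in\tS_{(1)}$ and $z_U$ in the second center of $\n$.

Take $M\in G^{[1]}$ with $M(V)\not\subseteq\bar P$. Skew-symmetry gives $M(V_2)\subseteq\bar P$. If $M(V_1)\not\subseteq\bar P$, then $M$ induces a nonzero $\beta:\Sigma\to T$, and $Y(\sigma,\sigma')=\sigma'(\beta\sigma)$ is skew-symmetric. From $z_T^3=0$ we get $(z_3-z_2)^3Y=0$, and so $(z_3-z_1)^3Y=0$. If $M(V_1)\subseteq\bar P$, then $M$ induces $\gamma:U\to T$, and $\sigma_v\gamma=-M(v)_U\in P_U$. So $Y(u,\sigma)=\sigma\gamma u$ also satisfies $(z_3-z_1)^3Y=0$. In both cases $Y\ne0$, and a polynomial of degree $4$ in $\delta_3-\delta_2$ kills $Y$. This contradicts Lemma \ref{le:AD}.

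\smallskip
\emph{Second, $G=\bar P+\tS$.} Let $B'$ be the bracket with values in $G/(\bar P+\tS)$, on which $\tS$ acts trivially. By \eqref{eq:1}, $B'(F_2,F_2)=0$. Lift $c,c'\in\fc$ to operators which kill $U$. They act trivially on $T$, so $cc'V\subseteq V_2$. For suitable $c,c'$ we have $cc'\ne0$, and then $cc'V$ generates $V$ under $\tS$. As $F'\subseteq F_2$, it follows that $B'(F',F)=0$.

If $B'\ne0$, then $V$ has a nonzero $\tS$-invariant form with $V_2$ isotropic. As in Lemma \ref{le:first}, $\tS_{(1)}$ then acts nilpotently, so it kills $U$. By \eqref{eq:c}, $cV$ and $c'V$ lie in $V_2$. Hence $cc'V$ is in the radical of the form, a contradiction. Thus $T=S/S_{(0)}$.

\smallskip
Now embed $V$ in the $\tS$-module coinduced from $U$, filtered by the order of vanishing along $\tS_{(-1)}$. Then $1\ot U\subsetneq\gr V\subseteq R\ot U$, where $R$ is the graded algebra of divided powers on which $\gr S$ acts by vector fields. Write $X_c$ for the action of $c\in\gr S$ on the tensor module $R\ot U$. The frame is full as soon as $\gr V$ contains $f\ot U$ for all polynomials $f$ of degree $\le4$ in the coordinates.

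An operator of positive degree on $R\ot U$ is determined by its commutators with $T_0$. So, by induction, the leading terms of the elements of $\tS+k$ have the form $X_c+f$, with $f\in R$, and every $c\in\gr_1S$ occurs. If multiplication by $T_0^*=R_1$ preserves $\gr V$, then the frame is full; in type $K$ the last coordinate is obtained by commuting with $\gr_1S$. This happens if a nonconstant $f$ is a leading term.

Otherwise each homogeneous $c$ of positive degree has a unique leading term $X_c+f_c$. On $\gr_1S$ the map $c\mapsto f_c$ is $\s$-equivariant. So it is zero in types $S$ and $H$, and in types $W$ and $K$ it is removed by twisting $U$ with a character of $\gr_0S$. Commuting with $T_0$ then gives $f_c=0$ in all degrees. Thus we may assume that $\gr V$ is a submodule of the tensor module.

Let $e=\xi\ot t\in\s$ be a transvection. In types $W$ and $S$, the field $\xi^a\partial_t$ acts as $Y_a=\xi^a\partial_t\pm a\xi^{a-1}\rho(e)$, and
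\[
Y_1Y_{j+1}-Y_0Y_{j+2}=(j+1)\xi^j\rho(e)^2\qquad(j=0,1).
\]
In types $H$ and $K$, the generating function $f(\xi)$ acts as $X_f=fD_0+f'D_1+f''\rho(e)$, with $e$ suitably normalized, where $\xi,D_0,D_1,\rho(e)$ commute. So
\[
\sum_{i=0}^4(-1)^i\binom4iX_{\xi^i}X_{\xi^{4-i+j}}=24\,\xi^j\rho(e)^2\qquad(j=0,1).
\]
Hence $\rho(e)^2$ and $\xi\rho(e)^2$ preserve $\gr V$. If the operators $\rho(e)^2$ generate a nonzero algebra $A$, then by \eqref{eq:block} $A\rho(e)^2A$ contains $1$ for generic $e$. So multiplication by $\xi$ preserves $\gr V$, and the frame is full.

Let then $\rho(e)^2=0$ for all $e$. The $\s$-module $U$ is restricted, and the long coroots have eigenvalues $0,\pm1$, and $0$ or $1$ on a highest weight vector. So the highest weight is zero or fundamental. These modules extend to $\gr_0S$, and hence $U$ is irreducible for $\s$.

If $\dim U=1$, then $\gr V$ is a module of densities containing $1$ and $T_0^*$. In types $W$, $S$, $H$ with $m\ge2$, the fields $\xi^a\partial_t$ applied to $T_0^*$ give all $\xi^a$, $a\le4$. For $K$ and for $m=1$, if the weight of the densities is not zero, then $X_f1$ is a nonzero multiple of $\partial f/\partial t$, where $t$ is the last coordinate. If the weight is zero, apply the $X_f$ to $T_0^*$ instead, using induction on the power of $t$ in type $K$. In all cases the frame is full.

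If $U$ is fundamental, so is the frame. The required jets are obtained by applying to $1\ot U$ the operators $Y_2,Y_3$, or $X_{\xi^3},X_{\xi^4}$. In type $K$, the operators $X_{t\xi^2}$ give $\Hom(T/T_0,U)$.
\end{proof}

\section{Isotropic frames}

In this section the frame is full or fundamental, and \emph{isotropic}: $B(F_1,F_1)=0$. For $v\in F_1$ put $\gamma_v=B(v,\cdot\,):U\to T$. Let $\Gamma$ and $\Gamma_0$ be the images of $F_1$ and $F_2$ under $\gamma$. By \eqref{eq:2} and \eqref{eq:3},
\begin{equation}\label{eq:5}
[v,w]_T=-\gamma_v\sigma_w-\gamma_w\sigma_v,\qquad
[v,w]_U=-\sigma_v\gamma_w-\sigma_w\gamma_v.
\end{equation}
The maps $\xi\ot w$ with $w\in W_\xi$ will be called \emph{special}.

\begin{proposition}\label{pr:contact}
If $T\ne T_0$, then $L$ has a symbol in row 3.
\end{proposition}
\begin{proof}
Write $\gamma'$ for $\gamma$ modulo $T_0$. Since $T_0$ is a submodule, $\gamma'_v\sigma_{v'}+\gamma'_{v'}\sigma_v$ vanishes on $T_0$. Let $\sigma_v$, $\sigma_{v'}$ restrict to special maps $\xi\ot w$, $\xi'\ot w'$, and evaluate at $t$ with $\xi(t)=0\ne\xi'(t)$. This gives $\gamma'_vw'=0$. Such vectors $w'$ span $U$, so $\gamma'_v=0$. The same relation then gives $\gamma'_{v'}=0$ for every $v'\in F_1$.

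Hence $B$ induces a symmetric map $b:U\times U\to T/T_0$ whose values span. The invariance of the bracket under $t\in T_0$ reads
\begin{equation}\label{eq:6}
\Omega(t,\gamma_vu)=b(\sigma_vt,u).
\end{equation}

Let the frame be full, and $b(w,u)=z\ne0$. By \eqref{eq:6}, every map $\xi\ot z$ is of the form $\Omega(\cdot,t')$. So $\Omega$ is nondegenerate with values in $kz$, and then $T/T_0=kz$. The form $b$ is nondegenerate, since $U$ is irreducible. Take $L_{(0)}=P+F_1$, and let $L_{(-1)}$ be the sum of $F$ and the preimage of $T_0$. Then $\g_{-1}=T_0\oplus U$ and $\g_{-2}=kz$, and the odd part of $\g_0$ is all of $\Hom(T_0,U)$. This is row 3.

Let the frame be fundamental, with $U=L(\omega_j)$. As $b$ is symmetric, $j\ge2$. Take $\xi,\xi'$ of weights $\pm\epsilon_1$, and $w,w'$ of weights $\pm\epsilon_1+\epsilon_2+\dots+\epsilon_j$. Then $b(w,w')=0$. By \eqref{eq:5} and \eqref{eq:6}, $[v,v']$ is zero on $T_0$ and has rank two on $U$. This is impossible.
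\end{proof}

For the rest of the section $T$ is irreducible.

\begin{proposition}\label{pr:consistent}
If $\Gamma=0$, then $L$ has a symbol in row 3, 8 or 10.
\end{proposition}
\begin{proof}
Take $L_{(0)}=P+F_1$ and $L_{(-1)}=P+F$, so that $\g_{-1}=U$, $\g_{-2}=T$ and $\g_0=P_U$. If $\sigma_v=\xi\ot w$, then by \eqref{eq:2} and \eqref{eq:4}
\begin{equation}\label{eq:7}
[v,u]_T=-\xi\ot B(w,u),\qquad [v,u]_Uu'+[v,u']_Uu=-\xi(B(u,u'))w.
\end{equation}

Let $m\ge2$. Then $B=B_1\ot b$, with $b$ a form on $U_2$ and $B_1:U_1\ot U_1\to T$ a nonzero $\s$-map. So $U_1=L(\lambda)$ is restricted. By Lemma \ref{le:equiv}, $T$ has a weight fixed by $w_0$. Hence $\s=\fsl_m$ with $m=2s+1$, and $\lambda+w_0\lambda=\epsilon_c$, where $c=s+1$. Normalize the coordinates of $\lambda$ by $\lambda_c=1$, so that $\lambda_i+\lambda_{m+1-i}=1$ for $i\neq c$.

In \eqref{eq:7} take for $\xi$ the $c$th coordinate, $u=v_+\ot a$ and $u'=v_-\ot a'$, where $v_\pm$ are the highest and lowest weight vectors and $b(a,a')\ne0$. Take $w=w_\mu\ot a''$, where $\mu$ is an extremal weight with $\mu_c=\lambda_m\le0$. By \eqref{eq:U12}, $\mu$ is obtained from $\lambda$ or $w_0\lambda$ by adding some $\epsilon_j-\epsilon_c$, and $a''\in ka+ka'$. So $\lambda_m=0$ and $U_1=\Lambda^sT^*$. Counting the weights $\mu$ gives $\binom{2s}{s+1}\le2s$, that is, $s\le2$. If $s=1$, then $b$ is skew-symmetric and $\dim U_2=2$, which is row 8. If $s=2$, then $b$ is symmetric, and $a=a'$ gives $\dim U_2=1$, which is row 10.

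Let $m=1$, $T=kt$, and regard $B$ as a symmetric form. We must show that $P_U\supseteq\so(U)$. For $n\le4$ this follows from irreducibility, so let $n>4$. By \eqref{eq:7},
\begin{equation}\label{eq:8}
P_Uu=U\quad\text{whenever }B(u,u)\ne0.
\end{equation}
The algebra $P_U$ is primitive, and satisfies (N) because $[P_U,P_U]\subseteq\so(U)$. Suppose that it has a factor of Cartan type. Take $c,c'\in\fc$ with $cc'\ne0$. Then $cU+c'U$ contains a nonisotropic $u$, and $P_Uu\subseteq S_{(1)}U\ne U$ by \eqref{eq:c}. So all factors are classical. Adjoint modules of rank $\ge2$ violate \eqref{eq:8}. Hence, by Proposition \ref{pr:skew}, we may assume that $P_U^{[1]}=0$.

Then $[F_2,F]$ acts trivially on $U$, by \eqref{eq:7}. So $x(w,u)=[v,u]_U$ depends only on $u$ and on $w=\sigma_v(t)$. Let $I$ be the ideal of $P_U$ formed by the operators $J=[t,c]_U$, where $c\in P$ acts trivially on $T$ and $U$. Taking $c\in[F_2,F]$ shows that $I$ contains all $x(w,u)$, so $Iu=U$ for nonisotropic $u$, and $\dim I>4$. On the other hand, $\sigma_{cu}(t)=Ju$, and $2[cu,u]=[c,[u,u]]$ gives
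\[
2x(Ju,u)=-B(u,u)J.
\]
So no nonzero $J\in I$ kills a nonisotropic vector. But the factors contained in $I$ have total rank $\ge2$, so a nonzero element of their Cartan subalgebra kills $v_++v_-$. This is a contradiction.
\end{proof}

\begin{lemma}\label{le:reframe}
If $\Gamma$ is spanned by one isomorphism $\gamma:U\to T$, and $m\ge2$, then $L$ has a symbol in row 1 or 2. If instead $m=1$, then $P$ does not annihilate $\gamma$.
\end{lemma}
\begin{proof}
Identify $U$ with $T$ by $\gamma=\gamma_d$, and let $Q=\{v\in F_1:\gamma_v=0\}$. On a complement to $kd$ in $F/Q$, the map $B(u,u)$ is an element of $S^2T^*\ot T$. A change of complement adds $2\varphi(u)u$, with $\varphi\in T^*$. The class modulo such terms is $\s$-invariant. It is zero, because $S^2T^*\ot T$ has no zero weight if $m\ge2$, and trivially if $m=1$.

So there is a complement on which $B=0$, and the invariance of $B$ shows that it is $P$-stable. Its preimage $F_1'$ is a hyperplane, which is not $E$-stable by Lemma \ref{le:first}. The subalgebra $P+F_1'$ gives $\g_{-1}=(m|1)$, and the odd part of $\g_0$ is a submodule of $T^*\oplus T$ which projects onto both summands. For $m\ge2$ it is everything (row 1), or the graph of a symplectic form (row 2). For $m=1$, \eqref{eq:5} provides an element of $P$ which acts nontrivially on $F/F_1'\cong k\gamma$.
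\end{proof}

\begin{proposition}\label{pr:depthone}
If $\Gamma\ne0$, then $L$ has a symbol in row 1, 2, 4, 6 or 7.
\end{proposition}
\begin{proof}
The subalgebra $P+F_1$ gives $\g_{-1}=T\oplus U$, and the odd part of $\g_0$ consists of the pairs $(\sigma_v,\gamma_v)$. If $\Gamma_0=0$, then $\gamma_v=\Theta(\sigma_v)$ for a nonzero $P$-map $\Theta$.

\smallskip
\emph{Suppose first that $U_1=k$}, so that the frame is full. If $\Gamma_0\ne0$, then \eqref{eq:5} gives $P_T=\gl(T)$ and $P_U=\gl(U)$. As $\h$ is irreducible on $U$, $\g_0$ contains $\fsl(T)\oplus\fsl(U)$, and so $\Gamma_0=\Hom(U,T)$. This is row 1; for $m=n=1$ use Lemma \ref{le:reframe}.

Let $\Gamma_0=0$ and $m\ge2$. By invariance $\s=\fsp(T)$ and $\Theta(\xi\ot w)u=b(w,u)\xi^\sharp$, where $\sharp:T^*\to T$ comes from the symplectic form. The two operators in \eqref{eq:5} are, up to sign,
\begin{equation}\label{eq:9}
b(w,w')\,\xi'\ot\xi^\sharp+b(w',w)\,\xi\ot\xi'^\sharp,\qquad
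\xi(\xi'^\sharp)\bigl(b(w',\cdot)\ot w-b(w,\cdot)\ot w'\bigr).
\end{equation}
If $b$ is symmetric, we get row 2. If $b$ is skew-symmetric, these operators lie in $\csp(T)$ and $\csp(U)$ only if $m=n=2$, and we get row 6.

Let $\Gamma_0=0$ and $T=kt$, and write $\gamma_vu=b(\sigma_vt,u)t$. For $x\in P$, invariance gives $b(xu',u)+b(u',xu)=2x_Tb(u',u)$. If $v\in F_2$ and $t^2v=w$ in $U$, then $x(u)=[v,u]$ satisfies $x(u)_T=-b(w,u)$ and $x(u)u=0$. Hence
\begin{equation}\label{eq:10}
b(x(u')u,u)=2b(w,u)b(u',u).
\end{equation}
For symmetric $b$, take $u'=u$ to get a contradiction. For skew-symmetric $b$, \eqref{eq:10} shows that $c=[y,u']$ acts trivially on $T$ and $U$ if $y\in F_3$. So $0=B(cu,u)=b([t,c]u,u)t$. But $[t,c]_U=[ty,u']_U$, and $v=ty$ has an arbitrary jet. This contradicts \eqref{eq:10}.

\smallskip
\emph{Suppose now that $U_1\ne k$.} We claim that $U$ is $T$ or $T^*$ as an $\s$-module. By the Borel fixed point theorem, the least rank of a nonscalar element of $\rho(P_T)+k$ is that of a transvection of $\s$, provided $\rho$ is restricted and this least rank is below $\dim U_1$. Also, the operators in \eqref{eq:U12} never have rank one if $U_2\ne k$. If the frame is full and $\Gamma_0\neq0$, then $P_U=\gl(U)$ and the claim is clear. In the other cases $\rho$ is restricted, being fundamental or admitting the invariant $\Theta$. So it suffices to find an operator of rank one in $P_U$.

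If $\Gamma_0\ne0$, or if $\Theta$ vanishes on the special maps, \eqref{eq:5} provides one. Otherwise, for special $\sigma=\xi\ot w$ and $\sigma'=\xi'\ot w'$, the algebra $P_U$ contains
\begin{equation}\label{eq:11}
\xi\Theta(\sigma')\ot w+\xi'\Theta(\sigma)\ot w',
\end{equation}
and these operators are not all zero.

In a fundamental frame, a transvection has rank $\le2$ only on $T$, on $T^*$, on $\Lambda^2T$ for $\fsl_4$, and on the five dimensional module of $\fsp_4$. In the third case $T\ot T\ot U\ot U$ has no zero weight, so $\Theta=0$. In the fourth, $\Theta(\xi\ot w)=b(w,\cdot)\ot\xi^\sharp$ on special maps, and the end of the proof of Proposition \ref{pr:contact} excludes it.

In a full frame, suppose that there is no operator of rank one. Taking $\sigma=\sigma'$ gives $\xi\Theta(\sigma)=0$. So $[v,v]_U=0$, and $[v,v]_T$ is scalar, whence $\Theta(\sigma)w=0$. Thus $b(w,u)=\xi'\Theta(\xi\ot w)u$ is skew-symmetric both in $\xi,\xi'$ and in $w,u$. Fix $\xi,\xi'$ with $b\ne0$. Then \eqref{eq:11} is $Z_{w,w'}=b(w,\cdot)\ot w'-b(w',\cdot)\ot w$. If $b$ is degenerate, some $Z_{w,w'}$ has rank one. If $b$ is nondegenerate and $n\ge4$, so does $[Z_{w,w'},Z_{w,w''}]$ for suitable $w',w''\perp w$. So $n=2$ and $U=T$. The claim is proved.

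Let $U=T^*$, with $\s=\fsl_m$, $m\ge3$. Then $S^2T^*\subseteq\Sigma$. For $\gamma\in\Gamma_0$, \eqref{eq:U12} and \eqref{eq:5} say that $\sigma\gamma+\sigma^t\gamma^t$ is scalar for all $\sigma\in\Sigma$. If $\Gamma_0\neq0$, this forces $\Gamma_0=\Lambda^2T$ and $\Sigma=S^2T^*$. Then $\Gamma=\Gamma_0$, as $S^2T^*\not\cong S^2T$, and we get row 4. If $\Gamma_0=0$, a nonzero map $\Theta:\Sigma\to T\ot T$ exists only for $m=4$ and $\Sigma=T^*\ot T^*$, through $\Lambda^2T^*\cong\Lambda^2T$. This is row 7.

Let $U=T$. Now $[\gamma_v,\sigma_w]+[\gamma_w,\sigma_v]$ is always scalar, and $\s\subseteq\Sigma$. So $\Gamma_0$ consists of scalars. Let $e=\xi\ot w\in\s$ be a transvection. There is $v\in F_2$ with jet $\xi^2\ot w$ and $\gamma_v=0$. Indeed, either $v$ can be corrected by an element of $F_3$, or $\gamma$ factors through $F_2/F_3\subseteq S^2T^*\ot T$, which has no zero weight. By \eqref{eq:2}, \eqref{eq:4} and \eqref{eq:U12}, $\gamma_{tv}(t)\in kt$ for all $t\in T$. Since $\sigma_{tv}=\xi(t)e$, it follows that $\gamma_y$ is scalar whenever $\sigma_y=e$. By the first relation, every element of $\Gamma$ is then scalar, and Lemma \ref{le:reframe} applies.
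\end{proof}

\section{Nonisotropic frames}

\begin{lemma}\label{le:fund}
Fundamental frames are isotropic.
\end{lemma}
\begin{proof}
By \eqref{eq:1}, it suffices to find an injective element of $\Sigma$. Let $\{\xi_i\}$ be a basis of weight vectors of $T_0^*$. There are at least $\dim T_0$ extremal weights in $U$, and the Weyl group is transitive on them and on the lines $k\xi_i$. By Hall's marriage theorem we can choose $w_i\in W_{\xi_i}$ of distinct extremal weights. Then $\sum\xi_i\ot w_i$ is injective on $T_0$. If $T\ne T_0$ and $n>\dim T_0$, add a generic element of $\Hom(T/T_0,U)$.

There remains $T=T_0\oplus kz$ with $U=T_0$. Put $s=\sigma_v|_{T_0}$ and $u=\sigma_v(z)$, which vary independently. For generic $v$ we have $B(v,v)=b(v,v)(z-s^{-1}u)$, where $b$ is $B$ modulo $T_0$. So the irreducible polynomial $\det s$ divides $b(v,v)$. If $b\ne0$ on $F_1$, then $\dim T_0=2$, $b(v,v)$ is a multiple of $\det s$, and $B(F_2,F_1)=0$. Take $v\in F_2$ and $v'\in F_1$ whose jets restrict to $\xi^2\ot w$ and $\xi'\ot w'$, where $w\in W_\xi$, $w'\in W_{\xi'}$ are nonzero, and take $t\in T_0$ with $\xi'(t)=0\ne\xi(t)$. By \eqref{eq:2}, $[v,v']_T(t)\notin T_0$, which is impossible.
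\end{proof}

\begin{proposition}\label{pr:noniso}
If a full frame is not isotropic, then $L$ has a symbol in row 2, 3, 5 or 9.
\end{proposition}
\begin{proof}
By \eqref{eq:1}, $m\ge2$, so Lemma \ref{le:T} applies.

Let $n\ge2$, and polarize \eqref{eq:1} on maps of rank one. This gives first $B(F_2,F_1)=0$, then $B(F_1,F_1)=0$ if $n\ge3$, and, for $n=2$,
\[
B(\xi\ot w,\xi'\ot w')=\det(w,w')\,\pi(\xi,\xi',\cdot\,),\qquad 0\ne\pi\in\Lambda^3T.
\]
The computation at the end of Lemma \ref{le:fund}, with independent $w,w'$, shows that $\pi(\xi,\xi',\cdot\,)\in T_0$. So $\pi$ is an $\s$-invariant in $\Lambda^3T_0$. Hence $\s=\fsl_3$ and $T=T_0$. With $L_{(0)}=P+F_2$ and $L_{(-1)}=P+F_1$ we get $\g_{-1}=T^*\ot U$, $\g_{-2}=T$ and $\g_{-3}=U$, which is row 9.

Let $n=1$, so that $\Sigma=T^*$. For $v\in F_2$ and $w\in F_1$, \eqref{eq:1} gives $B(v,w)=\beta_v\sigma_w$, with $\beta_v\in\Lambda^2T$. Let $\mathcal B=\{\beta_v:v\in F_3\}$. The $\fr$-module $S^2T^*$ is generated by a vector $\xi^2$ of $\s$-weight $-2\epsilon_1$, and this weight occurs neither in $T$ nor in $\Lambda^2T$. Therefore
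\begin{equation}\label{eq:12}
\Hom_\fr(S^2T^*,\Lambda^2T/\mathcal B)=0=\Hom_\fr(S^2T^*,T).
\end{equation}
The first equality shows that $\beta_v\in\mathcal B$ for all $v\in F_2$. The second one shows that $\mathcal B\ne0$, for otherwise $B(F_1,F_1)=0$. By \eqref{eq:2}, $\xi\ot\beta\xi\in P_T$ for all $\beta\in\mathcal B$ and $\xi\in T^*$. So $\mathcal B=\Lambda^2T_0$ if $\s=\fsl(T_0)$, while $\mathcal B$ is spanned by the invariant bivector $\beta_0$ if $\s=\fsp(T_0)$.

Suppose that $T=T_0$ and $\s=\fsl(T)$. Take $L_{(0)}=P+F_2$ and $L_{(-1)}=E+F_1$. Then $\g_{-1}=T\oplus T^*$ and $\g_{-2}=U$, and the odd part of $\g_0$ is $S^2T^*\oplus\Lambda^2T$. This is row 5.

Otherwise $\s=\fsp(T_0)$, and $T\neq T_0$ or $m\ge4$. Write $\beta_v=\varphi(v)\beta_0$, and extend $\varphi$ linearly to $F_1$. Then
\[
B(v,w)=\varphi(v)\beta_0\sigma_w+\varphi(w)\beta_0\sigma_v+q(\sigma_v,\sigma_w)\qquad(v,w\in F_1),
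\]
with $q\in\Hom(S^2T^*,T)$. A change of extension moves $q$ in a coset of a submodule isomorphic to $T$, and this coset is $\fr$-invariant. Now $H^1(\fr,T)=0$: a cocycle may be assumed to vanish on $\s$, and then it is an $\s$-map $\Hom(T/T_0,T_0)\to T$, that is, evaluation at a vector. So the coset contains an invariant, and by \eqref{eq:12} we can take $q=0$.

Thus $B$ vanishes on $F_1'=\ker\varphi$, which is $P$-stable by the invariance of $B$. The module $U'=F/F_1'$ has dimension two, and $P$ acts on it triangularly. The maps $\sigma_v:T_0\to U'$, $v\in F_1'$, form a space $\Hom(T_0,W)$. The preimage of $W$ is stable under $P$ and $T_0$, and hence under $E$. By Lemma \ref{le:first}, $W=U'$. Fix $d\in F_3$ with $\varphi(d)=1$, so that $B(d,d)=0$ and $B(F_1',d)\neq0$.

If $T\ne T_0$, the proof of Proposition \ref{pr:contact} applies to $F_1'$. Irreducibility was used there only to show that $b$ is nondegenerate, and here this follows from $b(d,d)=0$ and $b(\cdot,d)\ne0$. We get row 3.

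If $T=T_0$, then $m\ge4$ and $P_T\subseteq\csp(T)$. By \eqref{eq:5} for $F_1'$, $\gamma_v$ vanishes whenever $\sigma_v$ does. So $\Theta(\xi\ot w)u=b(w,u)\xi^\sharp$, and $b$ is symmetric by \eqref{eq:9}. It is nondegenerate for the same reason as before, and we get row 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $G$ is primitive, then Lemma \ref{le:first} and Proposition \ref{pr:prim} apply. If all its factors are classical, use Theorem \ref{th:classical}. In every other case, Lemma \ref{le:imprim} or Theorem \ref{th:cartan} provides a full or a fundamental frame. If the frame is isotropic, use Propositions \ref{pr:contact}, \ref{pr:consistent} and \ref{pr:depthone}. If not, it is full by Lemma \ref{le:fund}, and Proposition \ref{pr:noniso} completes the proof.
\end{proof}

\end{document}
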